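# Random walk on critical Ising triangulations: resistances, spectral dimension and displacement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the simple random walk on triangulations of the sphere weighted by the critical Ising model. We prove that in such a triangulation with $n$ vertices, all effective resistances are $n^{o(1)}$. From every starting point and for all $t\le n$, the walk returns at time $2t$ with probability $t^{-1}n^{o(1)}$ and travels a distance $t^{1/d}n^{o(1)}$, where $d>4$ is the dimension of $\sqrt3$-Liouville quantum gravity. We also determine the spectrum of the walk, its mixing time and its cover time, up to factors $n^{o(1)}$. In infinite volume, the spectral dimension is almost surely equal to 2. The proof builds flows of small energy one scale at a time, by coupling the peeling process with the exploration of a conformal loop ensemble on a quantum disk.

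## 1 Introduction

The Ising model on a random lattice, solved by Kazakov and Boulatov [Kaz86, BK87], is the basic example of two-dimensional gravity coupled to matter. At the critical temperature the spins change the universality class of the lattice, which is expected to resemble Liouville quantum gravity (LQG) with parameter $\gamma=\sqrt3$. For triangulations, the enumeration [BBM11], the local limits [CT20, AMS21, CT23] and the sizes of interfaces and clusters [CT20, AM22] are well understood. Much less is known about the lattice itself, for which no encoding by a walk with independent steps is available.

This paper is about the simple random walk on this lattice. Its spectral dimension was predicted to be 2 in [ABNRW98], and its displacement exponent should be the inverse of the dimension of LQG. We prove both statements.

**Critical Ising triangulations.** All maps are planar and rooted, and may have loops and multiple edges. Let $T_n$ be a random triangulation of the sphere with $n$ vertices, chosen with probability proportional to
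$$\sum_\sigma \nu_c^{\#\{\text{monochromatic edges of }\sigma\}},\qquad \nu_c=1+2\sqrt7,$$
where $\sigma$ ranges over the spin configurations on the faces, as in [CT20]. By Kramers–Wannier duality, the same law is obtained with spins on the vertices and parameter $\nu_*=1+1/\sqrt7$, as in [AMS21].

We write $\operatorname{dist}$ for the graph distance and $B_\rho(x)$ for the set of vertices within distance $\rho$ of $x$. The simple random walk is $(X_t)_{t\ge0}$, its law given the map and $X_0=x$ is $\mathbf P_x$, and $R_{\rm eff}$ is the effective resistance.

Let $d$ be the Hausdorff dimension of the $\sqrt3$-LQG metric [DDDF20, GM21a]. Its value is unknown, but $4.18<d<4.25$ [DG20].

**Theorem 1 (Random walk on $T_n$).** *Let $\eta,A>0$. With probability $1-O(n^{-A})$, the following hold for all vertices $x\ne y$ of $T_n$ and all integers $1\le t\le n$.*

*(1) $n^{-\eta}\le R_{\rm eff}(x,y)\le n^\eta$.*

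*(2) $n^{-\eta}\,t^{-1}\le \mathbf P_x(X_{2t}=x)\le n^{\eta}\,t^{-1}$.*

*(3) With $\mathbf P_x$-probability at least $1-n^{-\eta}$,*
$$1+\operatorname{dist}(x,X_t)\ge n^{-\eta}t^{1/d}\qquad\text{and}\qquad \max_{s\le t}\operatorname{dist}(x,X_s)\le n^{\eta}t^{1/d}.$$

**Corollary 2 (Spectrum).** *Let $1=1-\lambda_0>1-\lambda_1\ge\dots\ge1-\lambda_{n-1}$ be the eigenvalues of the walk. With probability $1-O(n^{-A})$, we have $n^{-\eta}k/n\le\lambda_k\le n^{\eta}k/n$ for all $k$. Moreover, the cover time and the mixing time of the lazy walk both lie between $n^{1-\eta}$ and $n^{1+\eta}$.*

**Infinite volume.** Let $T_\infty$ be the local limit of $T_n$ constructed in [AMS21], and $o$ its root vertex. As in [AM22], we use vertex spins and condition both ends of the root edge to have spin $+$.

**Theorem 3 (Spectral dimension and displacement exponent).** *Almost surely, the walk on $T_\infty$ started from $o$ satisfies*
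$$\mathbf P_o(X_{2t}=o)=t^{-1+o(1)}\qquad\text{and}\qquad\max_{s\le t}\operatorname{dist}(o,X_s)=t^{1/d+o(1)}.$$

**Remark.** (i) On the uniform infinite triangulation, the spectral dimension is also 2, but the displacement exponent is $1/4$ [GM21b, GH20]. Since $d>4$, the critical spins slow the walk down by a power of $t$.

(ii) Our results identify exponents. We prove neither the convergence of $T_n$ to an LQG surface nor an invariance principle for the walk.

**Local flows.** The above results rest on a localized form of the resistance bound. The *energy* of a flow is the sum of the squares of its values on the edges.

**Theorem 4 (Local flows).** *With probability $1-O(n^{-A})$, any two vertices $x\neq y$ of $T_n$ are joined by a unit flow of energy at most $n^\eta$, supported within distance $n^\eta\operatorname{dist}(x,y)$ of $x$.*

The proof is an induction on scales. Near a boundary arc of length $R$, we couple the peeling process with an exploration of a quantum disk, down to a length $r$ equal to a power of $R$ slightly smaller than 1. The coupling compares densities, so superpolynomially small probabilities stay superpolynomially small. A random Euclidean curve in the quantum disk then tells us how to assemble flows at scale $r$ into a flow at scale $R$.

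Different locations and scales use different quantum disks, so we must control the overlap between flows that come from unrelated couplings. For this we use graph distances. Along the way we show that all balls of radius $\rho$ have volume $\rho^dn^{o(1)}$ (Proposition 16).

**Related works.** For uniform triangulations, and for other maps encoded by walks with independent steps, the analogue of Theorem 3 is due to Gwynne and Miller [GM21b] and Gwynne and Hutchcroft [GH20]. Their proofs use the strong coupling with mated-CRT maps of [GHS20], which also gives the volume exponent [DG20]. The idea of importing exponents from LQG comes from these works. Lee [Lee21] showed under general assumptions that limits of planar graphs have spectral dimension at most 2. The reverse inequality depends on the model. Albenque, Ménard and Schaeffer [AMS21] proved that $T_\infty$ is recurrent.

The recent preprints [OAI26] announce much stronger results for self-dual Fortuin–Kasteleyn maps: convergence to LQG and, in the FK–Ising case, convergence of the spectrum and of the walk. Those maps have unconstrained face degrees and are encoded by Sheffield's bijection. They should be in the same universality class as $T_n$, but we know of no way to transfer results between the two models, and we do not use these preprints.

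We use the decomposition along loops of Borot, Bouttier and Guitter [BBG12] and its peeling version due to Budd [Bud18]. The computation in Appendix A is a variant of Budd's ricocheted random walk. The continuum exploration is due to Miller, Sheffield and Werner [MSW22], who noted that its boundary lengths match the limits of peeling processes found in [BBCK18].

**Outline.** Section 2 describes the peeling process, and Section 3 estimates distances inside a spin cluster. Section 4 constructs the coupling. Section 5 treats distances and volumes, Section 6 proves Theorem 4, and Section 7 derives the results on the walk. Two technical lemmas are proved in the appendices.

## 2 Tutte's equation and peeling along the loops

### 2.1 Boltzmann disks

From now on the spins are on the vertices. A *disk of perimeter $p$* is a map whose external face has degree $p$, whose other faces are triangles, and whose boundary vertices have spin $+$. Its boundary need not be simple.

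The triangles carrying both spins form disjoint closed chains, which we call *loops*. The *length* of a loop is its number of triangles. Each of these triangles has one monochromatic edge, on the outer or on the inner side of the loop. Counting these edges gives the *outer length* and the *inner length*. A set of vertices *touches* a loop if it contains a vertex of one of its triangles. The *clusters* are the connected components of the graph of monochromatic edges, and the *gasket* is the cluster of the boundary.

Let $t_c$ be the critical weight per edge. Give weight $g=(\nu_*t_c)^{3/2}$ to each monochromatic triangle, and $h=(\nu_*t_c^3)^{1/2}$ to every other triangle. Let $W_p$ be the total weight of the disks of perimeter $p$, with $W_0=1$. Normalizing the weights gives the law $\mathbb P_p$ of the *Boltzmann disk*. Set $u=2h$ and $w_p=u^pW_p$.

**Proposition A ([AM22, AMS21]).** *There are $c>0$ and $\delta\in(0,1/3]$ such that*
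$$w_p=c\,p^{-7/3}\big(1+O(p^{-\delta})\big).$$
*For each $p\ge1$, the $\mathbb P_p$-probability of having $n$ vertices is equivalent to a positive constant times $n^{-7/3}$.*

The first statement is the coefficient form of the singular expansion, with exponent $4/3$, of the algebraic series $Q^+$ of [AM22].

Gluing together the two boundary edges of a disk of law $\mathbb P_2$ gives a triangulation of the sphere, which we call the *Boltzmann sphere*. Up to a global spin flip, its root is uniform among the monochromatic edges.

**Notation.** An event is *negligible* if its probability is $O(n^{-A})$ for all $A$, uniformly in the other parameters. For an event concerning a Boltzmann disk, we only require this of its intersection with the event that there are at most $n$ vertices. We write $X\prec Y$, or $Y\succ X$, if $\{X>n^\eta Y\}$ is negligible for every $\eta>0$. When this is asserted for a family of objects, it is meant simultaneously.

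A *scale* is a number in $[n^{c},n]$, where $c>0$ is fixed but arbitrary. We set $L=\exp((\log n)^{2/3})$ and $\beta=2/d\in(1/3,1/2)$.

Every triangle has a monochromatic edge. So the unrooted law of $T_n$ has a bounded density with respect to that of the Boltzmann sphere conditioned to have $n$ vertices. By Proposition A, an event that is negligible for the Boltzmann sphere is negligible for $T_n$.

### 2.2 The peeling process

Peeling a boundary edge of a disk of perimeter $p$ has one of three outcomes [BBG12, Bud18].

- It reveals a monochromatic triangle, and leaves a hole of perimeter $p+1$.
- It reveals a whole loop, of outer length $k\ge1$ and inner length $m\ge0$, and leaves two holes of perimeters $p+k-2$ and $m$. There are $\binom{k+m-1}{m}$ such loops.
- The edge is glued to another boundary edge, which leaves holes of perimeters $i$ and $p-2-i$. We call this a *split*.

Given the outcome, the holes are filled by independent Boltzmann disks. An *exploration* is a sequence of peeling steps, where each edge is chosen using the past and independent randomness. If all holes are peeled to the end, those of perimeter 0 are in bijection with the vertices.

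A disk with at most $n$ vertices is exhausted in at most $3n$ steps. Hence a property whose failure is negligible for Boltzmann disks holds for all the holes of a given exploration, outside a negligible event. We use this without further comment.

Let $G_k$ have the law $\mathbb P(G_k=m)=\binom{k+m-1}{m}2^{-k-m}$. For $k\ge1$ and $i\ge0$, define
$$\mathsf q(k-2)=u^2\,\mathbb E[w_{G_k}]+\frac gu\mathbf 1_{k=3},\qquad \mathsf q(-i-2)=2u^2w_i .$$
A triangle or a loop changes the perimeter of the outer hole by $j$ with probability $\mathsf q(j)w_{p+j}/w_p$. Each split has probability $u^2w_iw_{p-2-i}/w_p$.

**Lemma 5.** *The measure $\mathsf q$ is a centered probability. For some $c_0>0$, both $\mathsf q(j)$ and $\frac12\mathsf q(-j)$ equal $c_0j^{-7/3}(1+O(j^{-\delta}))$ as $j\to\infty$.*

*Proof.* The asymptotics follow from Proposition A and the concentration of $G_k$ around $k$. If we describe a split by its smaller part, Tutte's equation reads
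$$w_p=\sum_j\mathsf q(j)\chi_p(j)\,w_{p+j},$$
where $\chi_p(j)\in[0,1]$ equals 1 for $j>-p/2-1$ and 0 for $j<-p/2-1$. Divide by $w_p$ and let $p\to\infty$. By dominated convergence, $\mathsf q$ has mass 1.

Now sum the identity $\sum_j\mathsf q(j)(\chi_p(j)w_{p+j}-w_p)=0$ over $p\ge P$. The terms with $|j|\le P/3$ give $-w_P\big(\sum_jj\,\mathsf q(j)+o(1)\big)$. The others give $O(P^{-8/3})=o(w_P)$. So the mean vanishes. ∎

Given its outer length, a loop is a sequence of fair coin tosses, up to a polynomially bounded density. Hence, outside a negligible event,
$$\text{any $\ell$ consecutive triangles of a loop carry $\ell/2+O(\sqrt\ell\log n)$ outer edges.}\tag{1}$$

To peel *with truncation at $S$* means to peel all holes, except that those of perimeter larger than $S$ are frozen. Let $V$ be the number of vertices obtained, that is, of holes of perimeter 0. Let $F$ be the number of frozen holes. The next lemma is proved in Appendix A.

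**Lemma 6 (Branching estimates).**

*(i) Let $\theta\in(2,7/3]$. Start from independent Boltzmann disks of perimeters $p_i\le S$, and let $M=\sum_i(1+p_i)^\theta$. Then $\mathbb E[V+S^\theta F]\le CM$, and $\mathbb E[(V+S^\theta F)^j]\le C_j(M+S^\theta)^j$ for all $j$. In particular, a Boltzmann disk has $O(p^{7/3})$ vertices on average.*

*(ii) Let $\eta>0$. Start from one disk of large perimeter $p$, and take $S=C_\eta p$. Then $\mathbb P_p(V\ge p^{2-\eta})\ge p^{-\eta}$.*

*(iii) For a suitable peeling algorithm, outside a negligible event, every branch of the tree of holes splits into at most $\log^2n$ stretches, such that the holes of each stretch have a common boundary vertex. Moreover, loops are nested at most $\log^2n$ deep.*

### 2.3 Units and runs

The following rule, with steps performed at rate one, prescribes the next edge to be peeled. We call this edge the *tip*.

- After a triangle or a loop, the tip is the leftmost or the rightmost new edge of the outer hole, according to a fair coin. If there is no new edge, it is the left or right neighbor of the old tip.
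- After a split, the tip is the edge of the larger hole that lies just beyond the swallowed arc.

Let $Y_t$ and $Z_t$ be the variations of the boundary length on the left and on the right of the tip. The *free process* is a pair of independent compound Poisson processes with jump measure $\mathsf q/2$. As long as the jumps are less than half of the current perimeter, the law of $(Y,Z)$ up to time $t$ has density
$$w_{p+Y_t+Z_t}/w_p\tag{2}$$
with respect to the free process.

A *unit at scale $r$* follows this rule up to and including the first jump larger than $r$ in absolute value. Its last step is a loop or a split, and leaves two holes, called its *children*. We root the children next to the last peeled edge, and call this place the *junction*. The *main child* is the larger one after a split, and the outer one after a loop.

The *strip* of the unit consists of what the earlier steps reveal, together with the fillings of the holes that they cut off. Its *border* is formed by the arc of the old boundary that was consumed and the new arc that replaces it. These two arcs have the same endpoints.

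**Lemma 7.** *Let $\Lambda\ge L$. In a hole of perimeter at least $\Lambda r$, perform $\Lambda^{1/10}$ units, each starting from the junction in the previous main child. Outside a negligible event:*

*(i) every unit starts with perimeter at least $\Lambda^{1/2}r$, and satisfies $|Y|,|Z|\le r\log^3n$ before its last step;*

*(ii) the holes cut off by each strip satisfy $\sum_i(1+p_i)^\theta\prec r^\theta$, for $\theta\ge2$.*

*Moreover, a unit that starts with perimeter at least $\Lambda^{1/2}r$ ends with a loop of outer length in $(r,3r]$ with conditional probability bounded below.*

*Proof.* Consider a unit with initial perimeter at least $\Lambda^{1/2}r$. Jumps larger than $r$ occur at a rate of order $r^{-4/3}$, and so do loops of outer length in $(r,3r]$. This gives the last claim. It also shows that a duration above $r^{4/3}\log^2n$ is negligible. Over this time, Bernstein's inequality for the free process without its large jumps, together with (2), gives the bound on $|Y|$ and $|Z|$. The number of jumps of size about $2^j$ is $\prec(r/2^j)^{4/3}$, which gives (ii) in view of (1).

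A unit ends with a split whose smaller part exceeds $\Lambda^{1/3}r$ with conditional probability $O(\Lambda^{-4/9})$. It is negligible that this happens $\sqrt{\log n}$ times. Each such split at most halves the perimeter, up to one edge. All other losses add up to $O(\Lambda^{1/2}r)$. Since $2^{\sqrt{\log n}}=o(\Lambda^{1/4})$, the perimeter stays above $\Lambda^{1/2}r$. ∎

A *run at scale $r$* starts in a hole of perimeter larger than $rL$, and performs units in this way until one of them ends with a loop. We call this loop the *marker* of the run. It is negligible that a run has more than $\log^2n$ units.

## 3 Distances inside a spin cluster

The next lemma allows us to compare two unrelated explorations of the same map.

**Lemma 8.** *In a Boltzmann disk:*

*(i) the endpoints of any boundary arc of length $\ell$ are joined by a monochromatic path of length $\prec\sqrt\ell$;*

*(ii) if $r$ is a scale and $t\ge1$, then for every vertex $v$, the monochromatic paths of length at most $t\sqrt r$ from $v$ touch $\prec t^4$ loops of length at least $r$ in total.*

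*Proof.* The gasket is a planar map with Boltzmann weights on its faces. Let $\mathbb P_p^\bullet$ be its law biased by a marked vertex $v$. Label each vertex by its distance to $v$, shifted so that the root has label 0.

We use the slice decomposition [BDG04, BG12]. There are weights $\mathsf R,\mathsf S>0$ such that the pointed partition function is $[z^0](z+\mathsf S+\mathsf R/z)^p$. The boundary labels form a bridge with steps $1,0,-1$ of weights $1,\mathsf S,\mathsf R$. Independent *slices*, of two types, are attached to the steps $0$ and $-1$.

A slice is either a single edge, or contains a face along which the labels form a bridge of the same kind. In the second case, independent slices are attached to that bridge in the same way. Every internal face appears once in this finite branching process, and the smallest label is that of $v$.

The mean number of gasket vertices under $\mathbb P_p$ is of order $(u(\mathsf S+2\sqrt{\mathsf R}))^p\,p^{11/6}$. It lies between 1 and $Cp^{7/3}$, so it is of order $p^{11/6}$. In particular, a statement whose failure is negligible under $\mathbb P^\bullet_p$ holds under $\mathbb P_p$ for all gasket vertices $v$, outside a negligible event.

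(i) Under $\mathbb P_p^\bullet$, the labels of the two endpoints differ by $\prec\sqrt\ell$. Take $v$ to be one of the endpoints.

(ii) Let $f(x)$ be the largest, over the two types, of the probabilities that a slice contains a label at least $x$ below its initial label. We first show that
$$f(x)\ge cL^{-2}x^{-2}\tag{3}$$
when $x$ lies between two fixed positive powers of $n$.

Take $p=x^2$, and perform one unit at scale $p/L$. With $\mathbb P_p$-probability at least $cL^{-2}$, it ends with a loop of outer length in $[2p,3p]$, while the rest of the boundary of the outer child has length in $[p/2,3p/2]$. By the estimate of the mean number of vertices, this event together with $\{v\text{ is in the outer child}\}$ has $\mathbb P_p^\bullet$-probability at least $cL^{-2}$.

Given this, the distances to $v$ inside the child form a bridge along its boundary. With probability bounded below, this bridge exceeds its minimum by more than $x$ on the whole part of the boundary that is not on the loop. Every monochromatic path from $v$ to the original boundary crosses that part. So one of the at most $p$ initial slices descends by $x$, which gives (3).

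Every cluster is the gasket of a hole. By (1), it therefore suffices to count, under $\mathbb P^\bullet_p$, the faces of degree at least $s=r/3$ within distance $\rho=t\sqrt r\le n$ of $v$. By a union bound we may fix the label $a\in[-n,0]$ of $v$.

Put $\rho'=2\rho\log n$. By (3), there is a bounded integer $i\ge1$ with
$$f(i\rho')\le\sqrt s\,f_1,\qquad\text{where }f_1=f((i+1)\rho').$$
Expand the slices one at a time. Let $M_k$ be the conditional probability, after $k$ expansions, that no label is at most $a-i\rho'$. This martingale is a product over the unexpanded slices, unless it has already vanished.

Suppose that the smallest label is $a$, and consider the expansion that reveals one of the faces being counted. Outside a negligible event, this face carries at least $cs$ slices of each type with initial label at most $a+\rho'$. The expansion therefore multiplies $M$ by at most
$$\frac{e^{-csf_1}}{1-f(i\rho')}\le1-\varepsilon,\qquad\text{where }\varepsilon\succ t^{-2}.$$
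Here we used $f(i\rho')\to0$, which holds because slices are finite.

Let $N_k$ count the expansions so far that multiply $M$ by at most $1-\varepsilon$. For $y\ge0$ we have
$$\sqrt y\,\exp\big(c\varepsilon^2\mathbf 1_{y\le1-\varepsilon}\big)\le(1+y)/2 .$$
Hence $\sqrt{M_k}\exp(c\varepsilon^2N_k)$ is a supermartingale. On our event $M$ ends at 1, so the number of faces is $\prec\varepsilon^{-2}\prec t^4$. ∎

## 4 Coupling with a quantum disk

### 4.1 Quantum disks

A *quantum disk* means a $\sqrt3$-quantum disk of prescribed boundary length [DMS21]. It carries an area measure $\mu$ and a metric $D$, which extends continuously to the boundary [HM22]. Multiplying boundary lengths by $x$ multiplies areas by $x^2$ and distances by $x^\beta$. The law is invariant under moving the root along the boundary by a given length. If one quantum disk is part of another, its own metric dominates the ambient one.

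**Proposition B ([MSW22, Theorems 1.2 and 1.5, Proposition 5.1]).** *Explore an independent $\mathrm{CLE}_3$ on a quantum disk of length $x$ by the symmetric conformal percolation interface, from the root to another boundary point. Let $(Y_t,Z_t)$ be the variations of the left and right boundary lengths of the unexplored domain. Positive jumps are discoveries of loops, and negative jumps are splits.*

*Before the end of the exploration, the law of $(Y,Z)$ up to time $t$ has density $(1+(Y_t+Z_t)/x)^{-7/3}$ with respect to two independent centered stable processes. With a suitable unit of time, each of these has Lévy measure*
$$c_0|y|^{-7/3}\big(\tfrac12\mathbf 1_{y>0}+\mathbf 1_{y<0}\big)\,dy.$$
*Given the boundary lengths, the unexplored domain, the interiors of the loops and the domains cut off are independent quantum disks.*

Units, strips, children and runs are thus defined in the continuum too. Each unit uses a fresh exploration aimed at the opposite boundary point. Lemma 7(i) and the last claim of Lemma 7 hold with the same proof.

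The following estimates are proved in Appendix B. Euclidean notions refer to the usual parametrization by $\mathbb R\times(0,\pi)$. For a Euclidean ball $b$, we write $kb$ for the concentric ball $k$ times larger.

**Lemma 9.** *Consider a quantum disk of length in $[1,n^2]$.*

*(i) For all $\varepsilon,A>0$ there is $C$ such that the following holds with probability $1-O(n^{-A})$. To each boundary arc of length $\ell\ge1$ one can associate a sequence of at most $n^\varepsilon$ Euclidean balls $b_i$, of radii at least $n^{-C}$, such that:*

- *consecutive balls intersect and have radii within a factor 2;*
- *$100b_i$ lies in the domain, and $10b_i$ has $D$-diameter at most $n^\varepsilon\ell^\beta$;*
- *for the first and the last ball, $10b_i$ lies within $D$-distance 1 of the respective endpoint of the arc.*

*In particular, arcs of length $\ell\ge1$ have $D$-diameter $\prec\ell^\beta$.*

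*(ii) Let $b$ be a fixed Euclidean ball of radius at least $n^{-C}$, with $10b$ in the domain. Then the shortest circuit around $2b\setminus b$ has $D$-length $\prec D(b,\partial(2b))$.*

*(iii) Every $D$-ball of radius $t\ge1$ has area $\prec t^d$.*

*(iv) Let $\eta>0$, and let $s$ be a scale at most the boundary length. Outside a negligible event, every $D$-ball of radius $n^\eta s^\beta$ centered on the boundary has area at least $n^{-\eta}s^2$.*

### 4.2 Coupling one unit

Given a scale $r$, we set
$$K=r^{\delta/200},\qquad R=Kr,\qquad J=K^3,\qquad E=Jr^{1-\delta/2}.\tag{4}$$
We will couple at most $J$ units, with errors of order at most $E$ on lengths. Since $\beta>1/3$,
$$JE^\beta\le r^\beta,\qquad J\sqrt E\le\sqrt r,\qquad E/r=o(1/J).\tag{5}$$

The two sides of a very long discrete loop can differ in length by more than $E$. To correct for this, when a unit ends with a loop, we give each inner edge an *effective length*: the number of outer edges between it and the next inner edge along the loop. All other edges have effective length 1.

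The two sides of the loop now match. The boundary of a hole contains $O(J)$ intervals of inner edges. So by (1), an arc of $\ell$ edges has effective length
$$\ell+O(J\sqrt\ell\log^2n).\tag{6}$$

**Lemma 10.** *Consider a hole satisfying (6), and a quantum disk of length in $[rL^{1/2},n^2]$. Suppose that this length and the effective perimeter of the hole differ by $e\le 2E$. Given a unit in the hole, one can sample the length data of a unit in the quantum disk, or declare failure, so that:*

*(i) failure is negligible;*

*(ii) the law of the continuum data, restricted to success, is at most $1+1/J$ times the true law;*

*(iii) on success, the processes $(Y,Z)$ differ by $o(r^{1-\delta/2})$ before the last step, and the last steps are of the same kind. The lengths of corresponding children differ by at most $e+r^{1-\delta/2}$.*

*Proof.* Remove the jumps larger than $r$ in absolute value from the two free processes. Match the remaining jumps monotonically, starting from $\pm r$, and match the leftover small continuum jumps with 0. By Lemma 5, a jump $j$ is matched with $j+O(|j|^{1-\delta})$.

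Both original processes are centered. So the difference is a Lévy process with jumps $O(r^{1-\delta})$, mean $O(r^{-1/3-\delta})$ per unit time, and variance $O(r^{2/3-2\delta}\log r)$ per unit time. By Bernstein's inequality it is $\prec r^{1-\delta}$ up to time $r^{4/3}\log^2n$.

Each true law is obtained from the corresponding free law by multiplying by three factors: the density in (2) or in Proposition B, the free probability of making no large jump, and the rate of the last jump. Weight our coupling by the discrete factors, so that the discrete unit has its true law.

Declare failure if the duration exceeds $r^{4/3}\log^2n$, if the bound of Lemma 7(i) on $Y$ and $Z$ fails, or if the two processes differ by more than $r^{1-3\delta/4}$. Failure is negligible. On success, the first two factors agree with their continuum versions up to a relative error $O(r^{-\delta}\log^2n+E/r)$.

It remains to match the last jump. Let $p$ and $x$ be the two perimeters just before it. To a loop of outer length $k$, associate a length uniform in $(k-3,k-2]$. The two rates agree up to the same relative error.

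A split at position $i$ has rate $c_0\big(i(p-i)/p\big)^{-7/3}(1+O(r^{-\delta}))$. In the continuum, the rate is $c_0\big(y(x-y)/x\big)^{-7/3}dy$ on $(r,x-r)$. Send the range of $i$ onto $(r,x-r)$ by effective length followed by an affine map. Cut this range into blocks of about $r^{1-\delta}$ edges, and choose $y$ uniformly in the image of the block containing $i$.

By (6), the relative error between the rates is $O(r^{-\delta}+E/r+Jr^{-1/3}\log^2n)=o(1/J)$. This proves (ii). The affine map shares the discrepancy between the two children, up to $O(r^{1-\delta})$, which proves (iii). ∎

### 4.3 The local exploration

A *seed* is one of the following two objects.

1. A rooted hole of perimeter larger than $rL$. Its *source* is its boundary. We pair it with a quantum disk of the same length.
2. The two holes left by a loop of outer length $k>rL$, found at the first step in a hole of perimeter $p\le R$. Its *source* is the boundary of the latter hole, and its root is the junction.

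We pair a seed of the second kind with a quantum disk of length $p$, conditioned on the following event: its exploration finds a loop of length in $[k,k+1]$ before time 1, and before $|Y|$ or $|Z|$ exceeds $1/4$. This event has probability at least $n^{-C}$, so the conditioning preserves negligibility. We regard this initial step as a first run.

Call *frontier arc* a boundary arc of any disk present before or after a unit. A disk that is not being continued by the current run is *active* if its length exceeds $rL$, and *final* otherwise. The *cells* are the strips and the final disks. The border of a final disk is its boundary.

The *skeleton* is the abstract graph obtained by gluing all these boundaries. A point is identified with itself as long as it survives. The two sides of a loop are identified, and so are the copies of a junction. The skeleton maps into the initial quantum disk, but not necessarily injectively.

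Fix $N\in[K^\beta,K^{\beta+1/100}]$. The *local exploration of radius $N$* proceeds as follows. As long as some boundary point of an active disk is joined to the root, in the skeleton, by at most $N$ frontier arcs of length at most $r$, we start a run at such a point. No run is started after $J/2$ units have been performed. All these decisions depend only on continuum lengths.

We perform the same units in the seed, using Lemma 10. In each pair made of a hole and a quantum disk, we align the roots and match the boundaries proportionally to effective length. This defines the *counterpart* of a boundary point or corner, and in particular tells us where to start each discrete unit. The discrete skeleton is defined in the same way, and also contains the edges crossing the markers.

The discrete process is an exploration in the sense of Section 2.2. Outside a negligible event, the law of the continuum lengths is at most $(1+1/J)^J\le3$ times their true law. Given these lengths, we sample the rest of the quantum disk from its true conditional law. So negligible events of either model are negligible for the coupling.

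**Lemma 11.** *Consider a curve between two skeleton points of the quantum disk, which does not meet the closure of an active disk before its end. Then the two points are connected in the skeleton by the borders of the cells that the curve meets. The same holds for a path in the seed, stopped when it reaches an active hole, if edges crossing the markers may also be used.*

*Proof.* We claim that two skeleton points with the same position $z$ are connected by borders of cells containing $z$. This follows by induction on the units. Indeed, uniformize the disk in which a unit is performed. The closed strip meets the boundary of this disk only in the consumed arc and, for a split, at the junction. It meets the closures of the children only along its border. A loop meets the previous boundary only at the junction.

The cells met by the curve form a finite closed cover of it. Since the curve is connected, they cannot be divided into two families with disjoint unions. Two cells can intersect only along their borders, so the claim gives the result.

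In the discrete case, the map is obtained by gluing the cells and the active holes along the skeleton. A path can leave the skeleton, or pass between two corners of the same vertex, only through one of these pieces. The result follows. ∎

A *link* in the discrete map is an edge, a frontier arc of length at most $r$, or a concatenation of at most $J$ frontier arcs of length at most $E$.

**Lemma 12.** *Outside a negligible event, the local exploration has the following properties.*

*(i) If two continuum points are on the border of one cell, any counterparts of them are joined by $\prec1$ links. If two corners are on the border of one discrete cell, or are joined by an edge crossing a marker, any counterparts of them are at $D$-distance $\prec r^\beta$.*

*(ii) A set of $D$-diameter at most $tr^\beta$, with $t\ge1$, meets the borders of $\prec t^d$ cells.*

*(iii) The exploration uses $\prec N^d$ units. For $r\le S\le R$, it has $\prec N^d(r/S)^2$ markers of length at least $S$.*

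*(iv) At the end, the active disks are at $D$-distance $\succ Nr^\beta$ from the root.*

*Proof.* (i) All perimeter discrepancies are $O(E)$. Thus one unit moves the counterpart of a surviving point along at most two frontier arcs of length $O(E)$. This remains true for points within $O(E)$ of an end of the consumed arc or of the junction, by passing through that end or that junction. Passing from one side of a marker to the other has the same effect, with one extra edge in the discrete map.

There are at most $J$ units, and loops are nested $\prec1$ deep. So two counterparts of a continuum point are joined by $\prec1$ links. By Lemma 9(i) and (5), two counterparts of a corner are at $D$-distance $\prec JE^\beta\le r^\beta$.

In both models, every point on the border of a cell is joined by an arc of length $\prec r$ to the starting point or to the junction of its unit. These two points are joined through an end of the consumed arc. This proves (i).

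(ii) Let $s\ge r$, and consider the markers of length at least $s$ that meet a set of diameter $ts^\beta$. By Lemma 9(iv), each of them encloses an area $\succ s^2$ within distance $\prec s^\beta$ of that set. The nesting of markers is the same in both models, so each point is enclosed by $\prec1$ of them. By Lemma 9(iii), there are $\prec t^d$ such markers.

The border of a cell is within distance $\prec r^\beta$ of the point where the marker of its run was found, and a run has $\prec1$ cells. Taking $s=r$ gives (ii).

(iii) All markers are found within $D$-distance $\prec Nr^\beta$ of the root. Apply the previous count with $s=r$ and with $s=S$. Since $N^d\le K^{2.05}$, the limit of $J/2$ units is not reached.

(iv) Take a nearly shortest curve from the root to the union of the active disks, and let $\ell$ be its length. By (ii) it meets $\prec1+\ell/r^\beta$ cells. By Lemma 11, its end is joined to the root by $\prec1+\ell/r^\beta$ arcs of length at most $r$. The exploration has stopped, so this number exceeds $N$. ∎

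## 5 Graph distances and volumes

### 5.1 Upper bound on distances

**Lemma 13.** *In a Boltzmann disk, the endpoints of any boundary arc of length $\ell$ are at distance $\prec\ell^\beta$. If $\ell\le R$, with $R$ as in (4), they are joined by a concatenation of $\prec K^\beta$ paths, each of which is an edge or a monochromatic path of length at most $\sqrt r$.*

*Proof.* We first show that the endpoints of an arc of length at most $R$ are joined by $\prec K^\beta$ links of some exploration. This is clear if the perimeter is at most $rL$. Otherwise, perform the local exploration of radius $K^\beta n^\eta$ from one endpoint, with $\eta$ small.

By Lemma 9(i), the counterparts of the endpoints are joined by a curve of length $\prec R^\beta$. By Lemma 12, this curve avoids the active disks and meets $\prec K^\beta$ cells. Lemmas 11 and 12(i) give the required links. The second statement now follows from Lemma 8(i) and (5).

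Fix $\eta_0>0$. We show that arcs of length $\ell$ have endpoints at distance $\prec n^{\eta_0}\ell^\beta$. This is trivial for $\ell\le n^{\eta_0}$. Suppose that it holds for all $\ell\le r$. By (5), every link has endpoints at distance $\prec n^{\eta_0}r^\beta$. So the bound holds for $\ell=R=r^{1+\delta/200}$. Finitely many such steps cover all lengths, and $\eta_0$ is arbitrary. ∎

### 5.2 Loops near a vertex

We now work on the Boltzmann sphere. Fix $\eta_0>0$ and put $\rho(r)=\lceil r^\beta n^{-\eta_0}\rceil$. An *$r$-step* is a path of length at most $\rho(r)$, or a monochromatic path of length at most $\sqrt r$.

Given an exploration, we say that a vertex is *tethered* to a loop at scale $r$ if the loop has length at least $r$, and the two are joined by at most $L$ boundary arcs of holes, each of length at most $2rL$. For example, the border of a cell is tethered to the marker of its run. Consider the statement

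> $\mathrm H(r)$: for every exploration, the vertices of any path of length at most $\rho(r)$ are tethered to $\prec1$ loops at scale $r$.

For monochromatic paths of length at most $\sqrt r$, and for single vertices, the same conclusion follows from Lemma 8.

**Lemma 14.** *Assume $\mathrm H(r)$. For every $\eta>0$ there is $\eta'>0$, not depending on $\eta_0$, such that the following holds outside a negligible event. For every vertex $x$, the paths from $x$ made of at most $K^\beta n^{\eta'}$ $r$-steps touch in total at most $n^\eta$ loops of length at least $Rn^{-\eta'}$.*

*Proof.* Every vertex is within distance 1 of a monochromatic edge. By rerooting and a union bound, we may assume that $x$ is the root. Put $S=Rn^{-\eta'}/4$ and $N=K^\beta n^{2\eta'}$, and call a hole *small* if its perimeter is at most $S$.

We explore the sphere as follows. All small holes are peeled. When this reveals a loop of outer length $k>S+1$, we obtain a seed of the second kind. Any other hole of perimeter larger than $S$ that appears is a seed of the first kind. By (1), it has perimeter at most $3S\le R$.

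In each seed we perform the local exploration of radius $N$, with a new quantum disk. Its final holes, and the holes cut off by its strips, are small. We treat them in the same way. Its active holes are left unexplored.

*There are $\prec1$ seeds.* By Lemmas 7(ii) and 12(iii), the small holes left by one seed satisfy
$$\sum_i(1+p_i)^{7/3}\prec N^dr^{7/3}.$$
If $\eta'$ is small, the sum is at most $K^{-1/4}S^{7/3}$ outside a negligible event, on which we stop the procedure. By Lemma 6(i), the number of seeds that these holes produce directly is $\prec1$, and has conditional mean $O(K^{-1/4})$. The initial hole also produces $\prec1$ seeds, with bounded mean. So the probability of having more than $j$ generations of seeds is $O(K^{-j/4})$. The claim follows by taking $j$ large.

*The paths do not reach an active hole.* Suppose that one of them reaches an active hole of some seed. Consider its part between the last previous visit to the source and the first visit to an active hole of this seed. By $\mathrm H(r)$, this part meets $\prec K^\beta n^{\eta'}$ cells.

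The counterpart of the source has $D$-diameter $\prec R^\beta$. By Lemmas 11 and 12(i), some active disk is therefore at $D$-distance $\prec R^\beta n^{\eta'}$ from the root of the seed. This contradicts Lemma 12(iv).

So every loop touched by the paths has been revealed. If its length is at least $4S$, then its outer length exceeds $S+1$ by (1), and it is a marker. By Lemma 12(iii), each seed has $\prec n^{(2d+2)\eta'}$ such markers. ∎

**Lemma 15.** *For every scale $R$, every ball of radius $\prec R^\beta$ in the Boltzmann sphere touches $\prec1$ loops of length at least $R$.*

*Proof.* We first prove $\mathrm H(r)$ for all scales. If $r^\beta\le n^{\eta_0}$, the path has at most two vertices, and Lemma 8 applies.

Assume $\mathrm H(r)$, and let $R=Kr$. A path of length at most $\rho(R)$ consists of $O(K^\beta)$ $r$-steps. By Lemma 13, a loop to which it is tethered at scale $R$ can be reached from it in $\prec K^\beta$ further $r$-steps. Lemma 14 shows that there are $\prec1$ such loops. This is $\mathrm H(R)$, and finitely many steps cover all scales.

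Now fix $\eta$, let $\eta'$ be given by Lemma 14, and choose $\eta_0<\eta'/2$. A path of length $R^\beta n^{\eta'/3}$ consists of at most $K^\beta n^{\eta'}$ $r$-steps, so Lemma 14 gives the result. ∎

### 5.3 Blocks and volumes

Fix a scale $R$, and explore the sphere as follows. In each hole of perimeter larger than $RL$, perform a run at scale $R$, starting next to the edge whose peeling created the hole. Peel all smaller holes, including those cut off by strips, with the algorithm of Lemma 6(iii) truncated at $RL$. The frozen holes start new runs.

Assign each vertex to the last run on its branch. This partitions the vertices into *blocks*, one for each run, and a *root block* for the vertices preceded by no run. Outside a negligible event, blocks have three properties.

(a) *Each block has $\prec R^2$ vertices.* This follows from Lemmas 7(ii) and 6(i), with $\theta$ close to 2.

(b) *Each vertex of a block is joined to the starting point of its run, and to its marker, by $\prec1$ edges and boundary arcs of holes of length at most $R$.* For the root block, the same is true with the root vertex. Indeed, the boundaries of consecutive holes on a branch are at distance at most 1, so Lemma 6(iii) leads from the vertex to the run. Lemma 7(i) then leads along the run. By Lemma 13, all these arcs lie within distance $\prec R^\beta$ of the vertex.

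(c) *A ball of radius $\prec R^\beta$ meets $\prec1$ blocks.* This follows from (b) and Lemma 15, since different runs have different markers.

**Proposition 16.** *Let $\mathcal V$ be the vertex set of the Boltzmann sphere. For all vertices $x$ and all $\rho\ge1$,*
$$\min(\rho^d,|\mathcal V|)\prec|B_\rho(x)|\prec\rho^d.$$
*Moreover, all degrees are $\prec1$, and the diameter is $\prec n^{1/d}$.*

*Proof.* By monotonicity it suffices to take $\rho=R^\beta$, with $R$ a fixed power of $n$. The upper bound follows from (a) and (c).

For the lower bound, suppose first that there is no run. Then by (b) the whole map has diameter $\prec R^\beta$. Otherwise, the argument for (b) shows that $x$ is within distance $\prec R^\beta$ of the starting point of a run.

In the hole where this run starts, consider another exploration from the same point: $n^{\eta/10}$ successive units at scale $R'=Rn^{-\eta}$. By Lemmas 7 and 6(ii), each unit has conditional probability at least $n^{-\eta/20}$ of ending with a loop whose inner hole, truncated at $CR'$, yields at least $R^2n^{-3\eta}$ vertices. It is negligible that no unit does so. As in (b), these vertices are within distance $\prec R^\beta$ of $x$. This proves the lower bound. The bound on the diameter follows by placing disjoint balls along a geodesic.

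Finally, consider the submap induced on $B_1(x)$. Each of its faces of degree 1 or 2 contains a vertex of $B_2(x)$. By Euler's formula it has $O(|B_2(x)|)$ edges, so $\deg x\prec1$. ∎

## 6 Construction of local flows

**Lemma 17.** *Consider a seed of the first kind, and a boundary point $y$ of its quantum disk at boundary length at most $R$ from the root. Let $\varepsilon>0$ be small, and perform the local exploration of radius $K^\beta n^{3\varepsilon}$. Outside a negligible event, there is a random curve from the root to $y$ with the following properties. It avoids the active disks, and the conditional probabilities $\vartheta(\mathcal C)$ that it meets the cells $\mathcal C$ satisfy*
$$\sum_{\mathcal C}\vartheta(\mathcal C)^2\le n^{3\varepsilon}.$$

*Proof.* Let $b_i$ be the balls of Lemma 9(i), and $\rho_i$ their radii. Pick independent uniform points in them, and join consecutive points by segments. Complete both ends by curves of $D$-length at most 2, which stay in fixed sets meeting $\prec1$ cells. The whole curve stays within $D$-distance $O(n^{2\varepsilon}R^\beta)$ of the root. By Lemma 12(iv), it avoids the active disks.

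The curve starts on the skeleton, so it meets a cell only if it meets its border. The $i$-th segment lies in $10b_i$, and it meets a border of Euclidean diameter $s$ with probability $O(s/\rho_i)$. By the Cauchy–Schwarz inequality, it suffices to show for each $i$ that
$$\sum\min(1,s/\rho_i)^2\prec1,\tag{7}$$
where the sum is over the borders that meet $10b_i$.

Let $s\in[n^{-1}\rho_i,\rho_i]$ be a power of 2. Cover $10b_i$ by $O((\rho_i/s)^2)$ balls $b$ of radius $s/8$ centered on a fixed grid. A border of diameter at least $s$ that meets $b$ crosses the annulus $2b\setminus b$.

Borders have $D$-diameter $\prec r^\beta$. So if there is such a border, Lemma 9(ii) gives a circuit around this annulus of $D$-length $\prec r^\beta$. Every border crossing the annulus meets that circuit. By Lemma 12(ii), there are $\prec1$ of them.

Thus each of the $O(\log n)$ values of $s$ contributes $\prec1$ to (7). The borders of diameter below $n^{-1}\rho_i$ contribute $O(Jn^{-2})$. ∎

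*Proof of Theorem 4.* Fix $\eta_0>0$. On the Boltzmann sphere, consider the statement

> $\mathrm F(R)$: any two vertices at distance at most $R^\beta$ are joined by a unit flow of energy $\prec n^{\eta_0}$, supported within distance $\prec R^\beta$ of them.

If $R^\beta\le n^{\eta_0}$, a geodesic will do. Assume $\mathrm F(r)$, and let $R=Kr$. By adding flows along a geodesic, $\mathrm F(r)$ extends to vertices at distance $\prec r^\beta$.

We first treat the endpoints $x,y$ of an arc of length at most $R$, on a hole of some exploration. If the hole has perimeter at most $rL$, then $\operatorname{dist}(x,y)\prec r^\beta$ and $\mathrm F(r)$ applies. Otherwise, take the hole rooted at $x$ as a seed, and apply Lemma 17.

By Lemma 11, the random curve yields a random sequence of distinct cells, each met by the curve, whose borders connect its two ends. Choose once and for all a vertex on the border of each discrete cell. By Lemmas 12(i) and 13 and by (5), the vertices of consecutive cells are at distance $\prec r^\beta$. The first and the last are at distance $\prec r^\beta$ from $x$ and $y$. Join all these pairs by the flows given by $\mathrm F(r)$, add up, and average over the curve.

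The result is a unit flow from $x$ to $y$ of the form $\Theta=\sum_{\mathcal C}\Theta_{\mathcal C}$. The flow $\Theta_{\mathcal C}$ has energy $\prec\vartheta(\mathcal C)^2n^{\eta_0}$, and it is supported within distance $\prec r^\beta$ of the border of $\mathcal C$.

If an edge is in the support of $\Theta_{\mathcal C}$, the marker of $\mathcal C$ is within distance $\prec r^\beta$ of it. By Lemma 15 at scale $r$, each edge is therefore in $\prec1$ of the supports. So the energy of $\Theta$ is
$$\prec n^{\eta_0}\sum_{\mathcal C}\vartheta(\mathcal C)^2\le n^{\eta_0+3\varepsilon}.$$
All borders are within $D$-distance $\prec R^\beta n^{3\varepsilon}$ of the root, and are joined to it by $\prec K^\beta n^{3\varepsilon}$ frontier arcs of length at most $r$. As in Lemma 12(i), each such arc corresponds to $\prec1$ links. So the support of $\Theta$ is within distance $\prec R^\beta n^{3\varepsilon}$ of $x$. Since $\varepsilon$ is arbitrary, the endpoints of arcs satisfy the conclusion of $\mathrm F(R)$.

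Now let $x,y$ be arbitrary vertices at distance at most $R^\beta$. By property (c), a geodesic between them meets $\prec1$ blocks at scale $R$. By property (b), $x$ and $y$ are therefore joined by $\prec1$ edges and arcs of length at most $R$, all within distance $\prec R^\beta$ of $x$. Adding the corresponding flows proves $\mathrm F(R)$.

Finitely many steps cover all distances up to the diameter, and $\eta_0$ is arbitrary. ∎

## 7 Properties of the random walk

We now work on $T_n$, and use only Theorem 4 and Proposition 16. For a function $f$ on the vertices, let $\mathcal D(f)$ be the sum of its squared increments along the edges. Pairing $f$ with the flows of Theorem 4 gives
$$|f(x)-f(y)|^2\le n^\eta\,\mathcal D\big(f|_{B_\rho(x)}\big),\qquad\rho=n^\eta\operatorname{dist}(x,y).\tag{8}$$

### 7.1 Annuli and exit times

**Lemma 18.** *For all vertices $x$ and integers $\rho\ge1$, the effective conductance between $B_\rho(x)$ and the complement of $B_{9\rho}(x)$ is $\prec1$.*

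*Proof.* Fix $\eta>0$. If $\rho\le n^{3\eta}$, the bound $n^{C\eta}$ follows by counting edges. Assume $\rho>n^{3\eta}$.

Consider the components $U$ of the complement of $B_{8\rho}(x)$ that are not contained in $B_{9\rho}(x)$. Each contains a ball of radius $\rho/2$ inside $B_{10\rho}(x)$, so there are $\prec1$ of them. It suffices to find, for each $U$, a function of energy at most $n^{C\eta}$ that equals 1 on $B_\rho(x)$ and 0 on $U$. We can then truncate these functions to $[0,1]$ and take their minimum.

Fix a dual path from a face at $x$ to a face touching $U$, and let $\omega$ denote the flux across it. We construct a circulation with $\omega=1$ and energy at most $n^{C\eta}$, supported at distances between $2\rho$ and $6\rho$ from $x$.

The boundary of the union of the triangles touching $B_{4\rho-1}(x)$ contains a closed path $\Gamma_0$ with $\omega\ne0$. All its vertices are at distance $4\rho$ from $x$. Put $s_j=\rho n^{-2j\eta}$. Given a closed path $\Gamma_j$ with $\omega\neq0$ and diameter at most $8s_j$, there are three cases.

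- If $s_j\le n^{3\eta}$, extract from $\Gamma_j$ a simple cycle with $\omega\ne0$. Its length is at most $n^{C\eta}$, and we use it as our circulation.
- Otherwise, if some ball of radius $4s_{j+1}$ centered on $\Gamma_j$ contains a closed path with $\omega\ne0$, call this path $\Gamma_{j+1}$ and continue.
- Otherwise, cover $\Gamma_j$ by at most $n^{C\eta}$ balls of radius $s=s_{j+1}n^{-\eta}$ centered on it. Join each pair of centers at distance at most $3s$ by a geodesic and by a flow from Theorem 4.

In the third case, the geodesic and the flow of a pair have the same flux, since both lie in a ball where all cycles have flux zero. For the same reason, $\Gamma_j$ has the same flux as a closed chain of these geodesics. So some simple cycle of centers has nonzero flux, and we add up the flows along it.

The procedure stops after a bounded number of iterations. Dividing by the flux, which is a nonzero integer, gives the required circulation.

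By planarity, this circulation is the gradient of a function on the faces. This function is constant on the faces touching $B_\rho(x)$, and constant on the faces touching $U$, and the two values differ by 1. Give each vertex the value of an incident face. This multiplies the energy by $\prec1$, because degrees are $\prec1$. ∎

**Lemma 19.** *Let $\tau$ be the exit time of a ball $B_\rho(x)$ that is not the whole map. Then $\mathbf E_x[\tau]\succ\rho^d$ and $\max_y\mathbf E_y[\tau]\prec\rho^d$.*

*Proof.* The mean exit time is at most the largest effective resistance times the sum of the degrees in the ball. This gives the upper bound.

For the lower bound, replace $\rho$ by $9\rho$. Let $M=n^\eta$. We may assume that $\rho\ge M^2$. Let $G(y)$ be the mean number of visits to $y$ before $\tau$, divided by $\deg y$.

The equilibrium measure $e$ of $B_\rho(x)$ is supported at distance $\rho$ from $x$ and satisfies $\sum_yG(y)e(y)=1$. Its mass is the conductance of Lemma 18. So $G(y)\ge\lambda$ at some $y$ at distance $\rho$, where $\lambda\succ1$. By the maximum principle, $G\ge\lambda$ along a path from $x$ to $y$.

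The function $f=\min(G,\lambda)$ has energy at most $\lambda$. Choose $\lfloor M\rfloor$ disjoint balls of radius $\rho/(3M)$ centered on the path. In one of them, $f$ has energy at most $2\lambda/M$. By (8), on the concentric ball of radius $\rho/M^2$ we have $|f-\lambda|^2\prec\lambda/M$, and hence $G\ge\lambda/2$. Therefore
$$\mathbf E_x[\tau]=\sum_yG(y)\deg y\succ(\rho/M^2)^d .$$
Since $\eta$ is arbitrary, this is the lower bound. ∎

### 7.2 The walk on $T_n$

*Proof of Theorem 1.* The upper bound in (1) follows from Theorem 4. The lower bound follows from $R_{\rm eff}(x,y)\ge1/\deg x$.

For $t\ge2$, let $\mathcal G=\sum_s(1-1/t)^s\,\mathbf P_x(X_s=x)$. The variational formula for the resolvent reads
$$\frac{\deg x}{\mathcal G}=\min_{f(x)=1}\Big\{\Big(1-\frac1t\Big)\mathcal D(f)+\frac1t\sum_yf(y)^2\deg y\Big\}.$$
If $\min f\le1/2$, the first term is $\succ1$ by (1). Otherwise the second term is at least $1/4$, because $t\le n$. So $\mathcal G\prec1$. Return probabilities at even times are decreasing, so the upper bound in (2) follows.

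By the Cauchy–Schwarz inequality and the degree bound, we get $\mathbf P_x(X_t=y)\prec1/t$ for all $x$, $y$ and $t\le n$. Summing over a ball gives the lower bound in (3).

Next let $\rho=\lceil(2tn^\eta)^{1/d}\rceil$. If the diameter is at most $2\rho$, the upper bound in (3) is trivial. Otherwise, Lemma 19 and the Markov property show the following: from any vertex, the walk needs more than $t$ steps to leave the ball of radius $\rho$ around it, with probability at least $n^{-2\eta}$.

To move by more than $n^{3\eta}(\rho+1)$ in $t$ steps, the walk must make $\lfloor n^{3\eta}\rfloor$ such exits in a row, each within $t$ steps. This has probability at most $2e^{-n^\eta}$. Since $\eta$ is arbitrary, this proves (3).

Finally, let $B=B_{n^\eta t^{1/d}}(x)$. Reversibility and the Cauchy–Schwarz inequality give
$$\mathbf P_x(X_{2t}=x)\ge\frac{\mathbf P_x(X_t\in B)^2}{\sum_{y\in B}\deg y}.$$
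Together with (3) and Proposition 16, this gives the lower bound in (2). ∎

*Proof of Corollary 2.* By Theorem 1(1), hitting times are $\prec n$, and $\lambda_1\succ1/n$. This gives the lower bound on $\lambda_k$, up to a factor $n^{\eta}$, for $k\le n^\eta$. For larger $k$, Theorem 1(2) gives $k(1-\lambda_k)_+^{2t}\prec n/t$. Taking $t=\lceil n^{1+\eta}/k\rceil$ yields $\lambda_k\ge c/t$.

For the upper bound we may assume that $n/k\ge n^{2d\eta}$. By Proposition 16, there are $k+1$ disjoint balls of radius $10\rho$, where $\rho=(n/k)^{1/d}n^{-\eta}$. By Lemma 18, each supports a function with energy $\prec1$ and squared norm $\succ\rho^d$. The min-max principle gives $\lambda_k\prec\rho^{-d}$.

The mixing time of the lazy walk is within a factor $O(\log n)$ of $1/\lambda_1$. The cover time is at least $n-1$, and at most $O(\log n)$ times the largest hitting time [LP17]. ∎

### 7.3 The infinite triangulation

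*Proof of Theorem 3.* Open the root edge of $T_\infty$, so that it can be peeled like a disk of perimeter 2, and let $\mathbb P_\infty$ be its law. Let $H(p)$ be the limit, as $m\to\infty$, of the ratio between the probabilities of having $m$ vertices under $\mathbb P_p$ and under $\mathbb P_2$. Consider a finite sequence of peeling outcomes that leaves holes of perimeters $p_i$. By Proposition A and the convolution rule for regularly varying sequences, its $\mathbb P_\infty$-probability is $\sum_iH(p_i)$ times its $\mathbb P_2$-probability.

The first step reveals a loop of outer length $k$ with $\mathbb P_2$-probability of order $k^{-14/3}$. By [AM22, Theorem 1.2], the $\mathbb P_\infty$-probability of this event is of order $k^{-2}$. Hence $H(k)=O(k^{8/3})$.

Under $\mathbb P_2$, a step in a hole of perimeter $p$ increases the total perimeter by an amount whose first three moments are $O(1)$, $O(p^{2/3})$ and $O(p^{5/3})$. So the total perimeter $\mathcal P_m$ after at most $m$ steps satisfies $\mathbb E_2[\mathcal P_m^3]=O(m^3)$. It follows that
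$$\mathbb P_\infty(\mathcal P_m>m^{10})\le C\,\mathbb E_2\big[\mathcal P_m^{8/3};\ \mathcal P_m>m^{10}\big]=O(m^{-1/3}).$$

Fix $\varepsilon>0$ and a large $t$. Peel edges adjacent to the vertices within distance $t$ of the root in the explored map, until none is left or $m=t^7$ steps have been made. If the peeling stops early, it determines the law of the first $t$ steps of the walk and the return probability at time $2t$.

Call the outcome *bad* if the peeling does not stop early, or if Theorem 1(2) or 1(3) fails at the root at time $t$, with $t^\varepsilon$ in place of $n^\eta$.

Take an outcome with $0<\mathcal P_m\le m^{10}$. Under $\mathbb P_2$, given this outcome, the number of vertices lies in $[t^{10},t^{C}]$ with probability at least $t^{-C}$, for some constant $C$. Indeed, the next step reveals a loop of length about $t^{10}$ with polynomial probability. Lemma 6(ii) then gives the lower bound on the number of vertices, and Lemma 6(i) gives the upper bound.

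For sizes in this range, bad outcomes have superpolynomially small probability, by Theorem 1 and Proposition 16. Since $\sum_iH(p_i)$ is polynomial in $t$, we conclude that $\mathbb P_\infty(\text{bad})=O(t^{-7/3})$.

The Borel–Cantelli lemma now gives the return probabilities. Applying it again to the walk, along $t=2^j$, gives the displacement by monotonicity. ∎

## A Proof of the branching estimates

For $f\ge0$, put $\psi(p)=f(p)/w_p$. After one step in a hole of perimeter $p\ge1$, the mean of the sum of $\psi$ over the resulting holes is
$$\frac1{w_p}\Big(\sum_{j\ge-p}\mathsf q(j)f(p+j)+u^2\sum_{k\ge1}w_{p+k-2}\,\mathbb E[f(G_k)]\Big).\tag{9}$$
The second sum accounts for the inner holes of loops. For $f=1$, the bracket equals
$$1-u^2\sum_{i\ge p-1}w_i\le1-cp^{-4/3}.$$

Let $f(p)=(1+p)^{-s}$ with $0<s<1$. By Lemma 5 and dominated convergence, the bracket is $f(p)\big(1+(c_0\kappa(s)+o(1))p^{-4/3}\big)$, where
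$$\kappa(s)=\int_0^\infty\Big(\frac{(1+y)^{-s}-1+sy}{y^{7/3}}+2\,\frac{(1-y)^{-s}\mathbf 1_{y<1}-1-sy}{y^{7/3}}+\frac{y^{-s}}{(1+y)^{7/3}}\Big)dy.$$
The three terms are Beta integrals, equal to
$$\frac{\Gamma(-\frac43)\Gamma(\frac43+s)}{\Gamma(s)},\qquad\frac{2\,\Gamma(-\frac43)\Gamma(1-s)}{\Gamma(-\frac13-s)},\qquad\frac{\Gamma(1-s)\Gamma(\frac43+s)}{\Gamma(\frac73)}.$$
The reflection formula gives
$$\kappa(s)=\frac{\sqrt3}{\pi}\,\Gamma(-\tfrac43)\,\Gamma(1-s)\,\Gamma(\tfrac43+s)\,\Big(\frac12-\cos\pi s\Big).$$
Thus $\kappa(s)<0$ for $s<1/3$, and $\kappa(s)>0$ for $s>1/3$.

*Proof of Lemma 6(i).* Let $s=7/3-\theta\in[0,1/3)$. Take $f(p)=\min(1,((1+p)/p_0)^{-s})$ with $p_0$ large. Then $\psi(p)$ is of order $(1+p)^\theta$, and (9) is at most $\psi(p)(1-cp^{-4/3})$ for all $p\ge1$. For large $p$ this follows from the sign of $\kappa$, and for the remaining $p$ from the case $f=1$.

So the sum of $\psi$ over the holes is a supermartingale. This gives the first moment bound. It also gives, starting from one disk,
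$$\mathbb E_p\Big[\sum\psi(q)q^{-4/3}\Big]\le C\psi(p),\tag{10}$$
where the sum is over the perimeters $q$ of all peeled holes.

Let $\Xi=V+S^\theta F$. We show by induction on $j$ that $\mathbb E_p[\Xi^j]\le C_j\psi(p)S^{\theta(j-1)}$. Write $\Xi^j$ as the sum of the $j$-th powers of the contributions of the terminal holes, plus the sum of $(\Xi_1+\Xi_2)^j-\Xi_1^j-\Xi_2^j$ over the steps that leave two holes. Here $\Xi_1$ and $\Xi_2$ are the contributions of those two holes.

The first sum is controlled by the first moment. By the induction hypothesis, the term of a step in a hole of perimeter $q\le S$ has conditional mean at most
$$CS^{\theta(j-2)}\,\mathbb E\big[((1+p_1)\wedge S)^\theta\,((1+p_2)\wedge S)^\theta\big]\le CS^{\theta(j-1)}q^{\theta-4/3}.$$
The inequality holds because a jump of size $k$ has probability $O(k^{-7/3})$ for $k\le q$, and $O(q^{7/3}k^{-14/3})$ for $k>q$. Now (10) completes the induction. The case of several disks follows by independence. ∎

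*Proof of Lemma 6(ii).* Take $f(p)=(1+p)^{-s}$ with $s=1/3+\varepsilon$. If we also stop at the holes of perimeter at most some large $p_0$, the sum of $\psi$ is a submartingale. By (10) and the case $f=1$, optional stopping applies.

Again by the case $f=1$, the frozen holes contribute at most $CS^{-s}/w_p$ on average. This is at most $\psi(p)/2$ if $S/p$ is large. So on average at least $cp^{2-\varepsilon}$ holes reach a perimeter at most $p_0$. Each yields a vertex with probability bounded below.

Thus $\mathbb E_p[V]\ge cp^{2-\varepsilon}$, while (i) gives $\mathbb E_p[V^2]\le Cp^{4+2\varepsilon}$. We conclude by the Paley–Zygmund inequality. ∎

*Proof of Lemma 6(iii).* In a hole of perimeter $p$, follow the rule of Section 2.3 until $|Y|$ or $|Z|$ exceeds $p/10$. If $p<20$, make a single step. Call this a *round*. All the resulting holes of positive perimeter start new rounds.

The holes peeled during a round have a common boundary vertex, opposite to the initial tip. By (2), with probability bounded below, a round has at least $cp^{4/3}$ steps, all in holes of perimeter of order $p$. So by (9) with $f=1$, a round multiplies the mean of $\sum1/w$ by at most $1-c$.

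Since $1/w$ is bounded below, it is negligible that some branch contains $\log^2n-1$ rounds. A branch that enters a loop starts a new round, which bounds the nesting. ∎

## B Estimates on the quantum disk

Let $Q=2/\gamma+\gamma/2>2$. The field of a quantum disk on $\mathbb R\times(0,\pi)$ is described in [DMS21]. Take the lateral part of a free boundary Gaussian free field (GFF), and add a two-sided Brownian motion with negative drift, conditioned to stay negative. Weight the law by the boundary length to the power $1/3$. Then add the constant that produces the prescribed length.

The weight is square integrable, so we may ignore it. With probability $1-O(n^{-A})$, the constant is $O(\log n)$, and the Brownian term is below $-c|t|$ for $|t|\ge C\log n$. On each unit window with $|t|\le n^C$, the field differs from a free boundary GFF plus a constant by $O((\log n)^{2/3})$, outside a negligible event. This changes lengths and distances by factors $n^{o(1)}$.

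We use the following facts about the GFF.

- The distance between two disjoint continua inside an open set, normalized by the circle average, has superpolynomial upper and lower tails [DFGPS20, Proposition 3.1].
- The similarly normalized internal diameter of a compact set has finite moments of order less than $4d/\gamma^2$ [DFGPS20, Proposition 3.9].
- The boundary length of an interval has all negative moments.

The first fact gives Lemma 9(ii).

*Proof of Lemma 9(i).* For a dyadic boundary interval $I$ of length at most 1, let $\varphi(I)$ be the average of the field on the semicircle with diameter $I$. Put
$$q(I)=|I|^{\gamma Q/2}e^{\gamma\varphi(I)/2}.$$
Let $\mathsf W_I$ be the Whitney box above $I$. Its $D$-diameter is $q(I)^\beta$ times a variable as in the second fact.

At generation $k$, the moment of order $Qd/(2\gamma)$ of this diameter is $O(2^{-kQ^2/4})$, and there are $2^k$ intervals per unit window. Since $Q>2$, we can sum over generations. We find that with probability $1-O(n^{-A})$, for $C$ large, the following sets have $D$-diameter at most 1: the Euclidean $n^{-C}$-neighborhoods of boundary points, and the two ends $\{\pm\operatorname{Re}z\ge C\log n\}$.

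Up to such end pieces, an arc of length $\ell$ is a union of $O(\log n)$ dyadic intervals. Their boxes can be linked into a chain of $O(\log^2n)$ adjacent boxes above subintervals of the arc. If the arc passes through an end of the strip, the chain crosses the strip there, at negligible $D$-cost. By the third fact, all these subintervals satisfy $q(I)\prec\ell$.

Cover each box by a grid of overlapping balls $b$ of radius $n^{-\zeta}|I|$, where $\zeta>0$. Call $b$ *bad* if $10b$ has $D$-diameter larger than $n^{\varepsilon/2}q(I)^\beta$.

Take a subfamily for which the balls $40b$ are disjoint. Given the field outside them, the fields inside are independent GFFs with zero boundary condition, plus harmonic functions. If $\zeta$ is small in terms of $\varepsilon$ and $A$, then with probability $1-O(n^{-A-C})$ these harmonic functions are at most $\varphi(I)+\frac\varepsilon4\log n$ on all the balls $20b$.

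By the second fact, each ball is then bad with conditional probability $O(n^{-\varepsilon/4})$. There are $O(n^{2\zeta})$ balls per box. So with probability $1-O(n^{-A})$, every box contains a bounded number of bad balls. The chain of boxes therefore contains a chain of $O(n^{2\zeta}\log^2n)$ balls that are not bad. ∎

*Proof of Lemma 9(iii).* Consider a whole-plane GFF with a singularity $\gamma\log|z|^{-1}$ at the origin. By [AFS20, Proposition 3.1], the area of its unit metric ball at the origin has all positive moments.

This field agrees on the unit Euclidean disk with that of the $\gamma$-quantum cone. By the first fact, the metric ball of radius $n^{-\eta}$ stays in that disk, outside a negligible event. By the scale invariance of the cone, its metric ball of any fixed radius $t$ at the origin has area $\prec t^d$.

Decorate the cone with an independent space-filling $\mathrm{SLE}_{16/3}$, parametrized by area. The decorated cone is stationary under time shifts [DMS21, Theorem 1.9]. Call a point *heavy* if its ball of radius $2t$ has area larger than $n^\eta t^d$. By stationarity, the heavy points visited in $[0,n^C]$ have a superpolynomially small mean area.

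The future of the curve fills, in order, a Poisson process of quantum disks [DMS21, Section 1.4]. Take the first one with length in $[1,2]$. The total area of the disks up to this one has a finite moment of some positive order. So this disk is filled before time $n^C$ with probability $1-O(n^{-A})$, if $C$ is large.

Suppose that one of its internal balls of radius $t\ge n^{-2}$ has area larger than $n^\eta t^d$. Then all the points of that ball are heavy, so the heavy points have at least polynomial area. This has probability $O(n^{-A})$. Scaling and a union bound over dyadic $t\le n^C$ complete the proof, since the total area is at most $n^C$. ∎

*Proof of Lemma 9(iv).* By (i), it suffices to treat one boundary point at a fixed boundary length from the root. Perform $L^{1/10}$ units at scale $s'=s/L$ from it.

By Lemma 7 and scaling, each unit has a conditional probability bounded below of ending with a loop whose interior has area at least $cs'^2$ and diameter at most $Cs'^\beta$. It is negligible that no unit does so. By (i), applied to the successive children, this loop is within distance $\prec s^\beta$ of the starting point. ∎
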